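\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\Col}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uf}{\mathcal{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Jf}{\mathcal{J}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tr}{\triangleright}
\newcommand{\tl}{\triangleleft}

\begin{document}

\title{On the equivalence of amenability and dual co-amenability
for locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a locally compact quantum group is amenable if and only if its
dual is co-amenable. We also extend Bekka's theorem to all locally compact
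quantum groups: a unitary corepresentation is right-amenable if and only if its
Hilbert--Schmidt corepresentation weakly contains the trivial one. Both results
follow from a characterization of equivariant conditional expectations by weak
containment. An example shows that right- and left-amenability of a
corepresentation are different properties.

\medskip
\noindent\emph{Subj.\ Class.}: Locally compact quantum groups,
corepresentations, amenability, weak containment.
\end{abstract}

\section{Introduction}

A locally compact group has an invariant mean exactly when its regular
representation weakly contains the trivial one. For quantum groups these two
conditions give two notions, amenability and co-amenability of the dual. The
second implies the first \cite{BT}. The problem of the converse goes back to
the work on Kac algebras in \cite{Vo,ES}. It was solved for discrete Kac
algebras by Z.-J.~Ruan \cite{Ruan}, and for all discrete quantum groups by
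E.~Blanchard and S.~Vaes \cite{BV} and by R.~Tomatsu \cite{To}. The general
case is recorded as open in \cite{NV} and, recently, in \cite{Vi}.

E.~B\'edos, R.~Conti and L.~Tuset \cite{BCT} approached the problem through
M.~Bekka's theory of amenable representations \cite{Bek}. Their main theorem
\cite[Theorem 9.5]{BCT} concerns a discrete quantum group whose dual has a
tracial Haar state. It says that a unitary corepresentation $U$ is
right-amenable if and only if the Hilbert--Schmidt corepresentation $U_{HS}$
has the \emph{weak containment property} (WCP). They deduced Ruan's theorem
from it and asked whether it holds more generally.

In this paper we prove their theorem for \emph{every} locally compact quantum
group (Theorem \ref{bekka}), and we deduce that \emph{amenability is always
equivalent to co-amenability of the dual} (Theorem \ref{main}). The source of
both results is a statement about actions on von Neumann algebras: an action
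has an invariant mean if and only if its canonical implementation has the WCP
(Theorem \ref{mean}). More generally, there is an equivariant conditional
expectation of $N$ onto $N_0$ if and only if $L^2(N_0)$ is equivariantly weakly
contained in $L^2(N)$ (Theorem \ref{relative}).

This last statement has several precursors. For the trivial quantum group it is
due to J.~Bannon, A.~Marrakchi and N.~Ozawa \cite[Appendix]{BMO}, who build on
work of G.~Pisier \cite{Pi} and U.~Haagerup \cite{Ha}. K.~De Commer and
J.~De Ro introduced the equivariant setting and proved that weak containment
yields an expectation \cite{DD1}. They proved the converse for compact and
discrete quantum groups acting on $\sigma$-finite algebras \cite{DD2}, which in
particular removes the traciality assumption from the theorem of \cite{BCT} on
separable Hilbert spaces. Our contribution is the converse in general.

The argument of \cite{BCT} uses the Powers--St\o rmer inequality on the matrix
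blocks of a discrete quantum group. We work instead with the distance to the
graph of the Tomita operator of a dual weight. The square of this distance is
an infimum of linear functions of the underlying state. It therefore makes
sense for non-normal states, and a Hahn--Banach argument transfers its value
from an invariant mean to normal states. Variational expressions of this kind
go back to W.~Pusz and S.~L.~Woronowicz \cite{PW} and H.~Kosaki \cite{Ko}, and
our use of duality is in the spirit of \cite{Pi,Ha}.

Section 2 collects the results that we quote, chiefly Vaes' construction of the
canonical implementation \cite{Va}. Section 3 is a modular interlude in which
we study the graph just mentioned. Section 4 is devoted to invariant means and
equivariant expectations. In Section 5 we treat amenable corepresentations, and
we show that right-amenability does not imply left-amenability, which answers
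another question of \cite{BCT}. Section 6 contains the equivalence announced in
the title.

\medskip
No separability is assumed. Inner products are linear in the first variable,
and $\omega_{\xi,\eta}=\langle\,\cdot\,\xi,\eta\rangle$,
$\omega_\xi=\omega_{\xi,\xi}$. For a vector $\eta$, we write $|\eta\rangle$ for
the operator $c\mapsto c\eta$ on $\C$ and $\langle\eta|$ for its adjoint. The
symbols $\iota$, $\Sigma$, $\odot$ and $\vt$ stand for an identity map, the
flip, the algebraic tensor product and the von Neumann tensor product. We use
leg numbering. For a weight $\theta$ we put
$\n_\theta=\{x:\theta(x^*x)<\infty\}$, and n.s.f.\ means normal, semifinite and
faithful. Conditional expectations are \emph{not} assumed to be normal. If $K$
is a Hilbert space and $\Uf$ an ultrafilter, $K^\Uf$ is the Hilbert space
ultrapower. A bounded operator on $K$ acts on $K^\Uf$ with the same norm, and
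keeps its name there. For modular theory we refer to \cite{Ta}.

\section{Preliminaries}

Throughout, $(M,\Delta)$ is a locally compact quantum group in the von Neumann
algebraic setting \cite{KV1,KV2}. It acts on the GNS space $(H,\Lambda)$ of its
left Haar weight $\varphi$, so every element of $M_*$ has the form
$\omega_{\zeta,\zeta'}$. The multiplicative unitary $W$ satisfies
$\Delta(y)=W^*(1\otimes y)W$. For $\mu\in M_*$ put
$\lambda(\mu)=(\mu\otimes\iota)W$. The norm closure of $\lambda(M_*)$ is the
C$^*$-algebra $\hat A_r$, and its weak closure is the von Neumann algebra of
the dual quantum group $(\hat M,\hat\Delta)$.

Let $\I$ be the set of $\mu\in M_*$ for which $\mu(x^*)$, $x\in\n_\varphi$, is
given by the inner product of a fixed vector of $H$ with $\Lambda(x)$. The dual
Haar weight $\hat\varphi$ has a GNS map $\hat\Lambda$ into $H$ such that
\[
\mu(x^*)=\langle\hat\Lambda(\lambda(\mu)),\Lambda(x)\rangle,
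\qquad \mu\in\I,\ x\in\n_\varphi ,
\]
and $\lambda(\I)$ is a $\sigma$-strong$^*$--norm core for $\hat\Lambda$. For
$y\in M$ write $y\mu=\mu(\,\cdot\,y)$. If $\mu\in\I$, the formula shows that
$y\mu\in\I$ and $\hat\Lambda(\lambda(y\mu))=y\hat\Lambda(\lambda(\mu))$.

Let $\hat T=\hat J\hat\nabla^{1/2}$ be the closure of
$\hat\Lambda(a)\mapsto\hat\Lambda(a^*)$. The unitary antipode is
$R(y)=\hat Jy^*\hat J$, and the unitary
\[
V=(\hat J\otimes\hat J)\Sigma W^*\Sigma(\hat J\otimes\hat J)\in B(H)\vt M
\]
satisfies $\Delta(y)=V(y\otimes1)V^*$. For $\omega\in M_*$ define
$\omega^\flat(y)=\overline{\omega(\hat Jy\hat J)}$, and let
$\Jf=\{\omega\in M_*:\omega^\flat\in\I\}$. For $\omega\in\Jf$ we set
\[
a_\omega=\lambda(\omega^\flat),\qquad
\eta_\omega=\hat J\hat\Lambda(a_\omega),\qquad
\rho(\omega)=(\iota\otimes\omega)(V^*).
\]

\begin{lemma}\label{basic}
Let $\omega,\omega'\in\Jf$.
\begin{itemize}
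\item[(1)] For $y\in M$ we have $y\omega\in\Jf$ and
$\eta_{y\omega}=y\eta_\omega$.
\item[(2)] For $a\in\n_{\hat\varphi}$ we have
$\rho(\omega)\hat\Lambda(a)=a\eta_\omega$.
\item[(3)] $\rho(\omega)^*\eta_{\omega'}
=\hat J\hat\Lambda(a_\omega^*a_{\omega'})$.
\item[(4)] The vectors $\hat\Lambda(a_\omega^*a_{\omega'})$ span a core for
$\hat T$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (1) follows from $(y\omega)^\flat=(\hat Jy\hat J)\omega^\flat$. Since
$(\omega_{\zeta,\zeta'})^\flat=\omega_{\hat J\zeta,\hat J\zeta'}$, the
definition of $V$ gives $\rho(\omega)=\hat Ja_\omega\hat J$. This proves (3).
It also proves (2), by the identity
$\hat Jb\hat J\hat\Lambda(a)=a\hat J\hat\Lambda(b)$ for
$a,b\in\n_{\hat\varphi}$. Finally, the vectors $b^*\hat\Lambda(c)$ with
$b,c\in\n_{\hat\varphi}$ span a core for $\hat T$, and
$\hat Tb^*\hat\Lambda(c)=c^*\hat\Lambda(b)$. We approximate first $b$ and then
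$c$ by elements of the core $\lambda(\I)=\{a_\omega:\omega\in\Jf\}$ and obtain
(4).
\end{proof}

A \emph{unitary corepresentation} is a unitary $U\in M\vt B(H_U)$ with
$(\Delta\otimes\iota)U=U_{13}U_{23}$. The norm closure of
$\{(\omega\otimes\iota)U:\omega\in M_*\}$ is then a non-degenerate
C$^*$-algebra \cite{Kus}. We say that $U$ has the \emph{WCP} if there is a net
$(\xi_i)$ of unit vectors in $H_U$ such that
\[
\lim_i\|U(\eta\otimes\xi_i)-\eta\otimes\xi_i\|=0,\qquad\forall\eta\in H .
\]
This is equivalent to weak containment of the trivial corepresentation in $U$
\cite{BCT,BT}.

An \emph{action} on a von Neumann algebra $N$ is an injective normal unital
$*$-homomorphism $\alpha:N\to M\vt N$ with
$(\iota\otimes\alpha)\alpha=(\Delta\otimes\iota)\alpha$. An \emph{invariant
mean} for $\alpha$ is a state $m$ on $N$ such that
\[
m((\omega\otimes\iota)\alpha(x))=\omega(1)m(x),\qquad
\forall x\in N,\ \omega\in M_* .
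\]
The quantum group $(M,\Delta)$ is \emph{amenable} if the action $\Delta$ has an
invariant mean. Its dual is \emph{co-amenable} if some state $\epsilon$ on
$\hat A_r$ satisfies $(\iota\otimes\epsilon)W=1$.

We let $N$ act in standard form on $K=L^2(N)$, with conjugation $J$ and
positive cone $\Pc$. Every n.s.f.\ weight $\theta$ on $N$ has a canonical GNS
map $\Lambda_\theta:\n_\theta\to K$. The following results are taken from
\cite[Proposition 3.7, Lemma 3.11, Propositions 4.1 and 4.2,
Theorem 4.4]{Va}.

\begin{theorem}[Vaes]\label{vaes}
Let $\alpha$ be an action on $N$ and $\theta$ an n.s.f.\ weight on $N$. The
crossed product acts standardly on $H\otimes K$. Let
$\tilde T_\theta=\tilde J\tilde\nabla_\theta^{1/2}$ be the Tomita operator of
the dual weight of $\theta$.
\begin{itemize}
\item[(1)] The vectors $\alpha(x^*)(u\otimes\Lambda_\theta(y))$, with
$x,y\in\n_\theta$ and $u\in D(\hat T)$, span a core for $\tilde T_\theta$, and
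\[
\tilde T_\theta\,\alpha(x^*)(u\otimes\Lambda_\theta(y))
=\alpha(y^*)(\hat Tu\otimes\Lambda_\theta(x)).
\]
\item[(2)] The conjugation $\tilde J$ does not depend on $\theta$.
\item[(3)] $U_\alpha=(\hat J\otimes J)\tilde J$ is a unitary corepresentation,
and $\alpha(x)=U_\alpha^*(1\otimes x)U_\alpha$ for all $x\in N$.
\item[(4)] If $\alpha(x)=Z^*(1\otimes x)Z$ for a unitary $Z\in M\vt N$ with
$(\Delta\otimes\iota)Z=Z_{13}Z_{23}$, then $\tilde J=Z^*(\hat J\otimes J)Z$.
\end{itemize}
\end{theorem}

We call $U_\alpha$ the \emph{canonical implementation} of $\alpha$. It is the
adjoint of the unitary used in \cite{Va}. From (3) we get
\begin{equation}\label{Jalpha}
\tilde J\alpha(x)\tilde J=1\otimes JxJ,\qquad x\in N.
\end{equation}
Like every Tomita operator, $\tilde T_\theta$ satisfies
$\tilde T_\theta^{-1}=\tilde T_\theta$ and
$\tilde T_\theta^*=\tilde J\tilde T_\theta\tilde J$. For $N=\C$ we have
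$\tilde J=\hat J$.

\section{Modular interlude}

In this section we fix an action $\alpha$ on $N$. We describe the graph of
$\tilde T_\theta$ by equations which involve neither a weight nor the Hilbert
space $K$, and then we study the distance to this graph.

\subsection{Adjoint pairs}

Let $\Col(N)=B(\C,H)\vt N$. Given an orthonormal basis $(\delta_k)$ of $H$, its
elements are the columns $X=\sum_k|\delta_k\rangle\otimes X_k$ with entries in
$N$ for which $X^*X=\sum_kX_k^*X_k$ is bounded. We regard them as operators
from $K$ to $H\otimes K$. They satisfy $Xy'=(1\otimes y')X$ for $y'\in N'$.

For $\omega\in M_*$ and $\eta\in H$ define a normal linear map
$L_{\omega,\eta}:\Col(N)\to N$ by
\[
L_{\omega,\eta}(X)=(\langle\eta|\otimes\omega\otimes\iota)
\bigl(V_{12}^*(\iota\otimes\alpha)(X)\bigr).
\]
If $\omega=\omega_{\zeta,\zeta'}$ and
$V(\eta\otimes\zeta')=\sum_k\delta_k\otimes\Omega_k$, then
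\begin{equation}\label{series}
L_{\omega,\eta}(X)=\sum_k(\omega_{\zeta,\Omega_k}\otimes\iota)\alpha(X_k).
\end{equation}
This series converges \emph{in norm}, since the sum over any set $S$ of indices
has norm at most $\|X\|\,\|\zeta\|\,(\sum_{k\in S}\|\Omega_k\|^2)^{1/2}$.

\begin{definition}
A pair $(X,Y)$ of elements of $\Col(N)$ is called an adjoint pair if
\[
L_{\omega,\eta_{\omega'}}(X)=L_{\omega',\eta_\omega}(Y)^*,\qquad
\forall\omega,\omega'\in\Jf .
\]
The set of adjoint pairs is denoted by $\G(N)$.
\end{definition}

Clearly $\G(N)$ is a weak$^*$-closed real subspace of $\Col(N)\times\Col(N)$.
One may think of $X$ and $Y$ as the Fourier transforms of an element of the
crossed product and of its adjoint.

\begin{lemma}\label{gen}
Let $x,y\in N$ and $u\in D(\hat T)$. Then
\[
X=\alpha(x^*)(|u\rangle\otimes y),\qquad
Y=\alpha(y^*)(|\hat Tu\rangle\otimes x)
\]
form an adjoint pair.
\end{lemma}

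\begin{proof}
As $\G(N)$ is closed, we may assume that $u=\hat\Lambda(a)$ with
$a\in\n_{\hat\varphi}\cap\n_{\hat\varphi}^*$. For $\omega\in\Jf$ and
$Z\in M\vt N$ we have
\[
(\iota\otimes\omega\otimes\iota)
\bigl(V_{12}^*(|\hat\Lambda(a)\rangle\otimes Z)\bigr)
=(a\otimes1)Z(|\eta_\omega\rangle\otimes1).
\]
Indeed, both sides are normal in $Z$, and for $Z=b\otimes c$ the identity
reduces to $\rho(b\omega)\hat\Lambda(a)=ab\eta_\omega$, which holds by Lemma
\ref{basic} (1) and (2). Moreover,
$(\iota\otimes\alpha)\alpha(x^*)=V_{12}\alpha(x^*)_{13}V_{12}^*$, so that
\[
V_{12}^*(\iota\otimes\alpha)(X)
=\alpha(x^*)_{13}V_{12}^*(|\hat\Lambda(a)\rangle\otimes\alpha(y)).
\]
Put $z=\alpha(x^*)(a\otimes1)\alpha(y)$. The two formulas give
$L_{\omega,\eta_{\omega'}}(X)
=(\omega_{\eta_\omega,\eta_{\omega'}}\otimes\iota)(z)$. In the same way,
$L_{\omega',\eta_\omega}(Y)
=(\omega_{\eta_{\omega'},\eta_\omega}\otimes\iota)(z^*)$, which is the adjoint
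of the former.
\end{proof}

\begin{lemma}\label{weak}
Let $(X,Y)\in\G(N)$ and write $U=U_\alpha$. Then
\[
\langle UX\kappa,\hat Ju\otimes\kappa'\rangle
=\langle\hat J\hat Tu\otimes\kappa,UY\kappa'\rangle,
\qquad\forall u\in D(\hat T),\ \kappa,\kappa'\in K.
\]
\end{lemma}

\begin{proof}
Let $\omega=\omega_{\zeta_1,\zeta_2}$ and $\omega'=\omega_{\zeta_1',\zeta_2'}$
belong to $\Jf$. Define operators on $H\otimes K$ by
\[
B=(1\otimes\langle\zeta_2|\otimes1)V_{12}^*(\iota\otimes\alpha)(X),\qquad
B'=(1\otimes\langle\zeta_2'|\otimes1)V_{12}^*(\iota\otimes\alpha)(Y).
\]
For $b,b'\in M$ we have $b\omega=\omega_{b\zeta_1,\zeta_2}$ and
$b'\omega'=\omega_{b'\zeta_1',\zeta_2'}$. Apply the definition of an adjoint
pair to these two functionals. By Lemma \ref{basic} (1), we get
\begin{equation}\label{ZZ}
\langle BZ(\zeta_1\otimes\kappa),Z'(\eta_{\omega'}\otimes\kappa')\rangle
=\langle Z(\eta_\omega\otimes\kappa),B'Z'(\zeta_1'\otimes\kappa')\rangle
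\end{equation}
for $Z=b\otimes t$ and $Z'=b'\otimes t'$, where $t,t'\in B(K)$ are arbitrary.
Both sides are sesquilinear and separately weakly continuous in $(Z,Z')$. Hence
\eqref{ZZ} holds for all $Z,Z'\in M\vt B(K)$, and we may take $Z=Z'=U^*$.

We have $(\iota\otimes\alpha)(X)U_{23}^*=U_{23}^*X_{13}$. Also,
$V_{12}U_{13}V_{12}^*=U_{13}U_{23}$ gives
$V_{12}^*U_{23}^*=U_{13}^*V_{12}^*U_{13}$. It follows that
\[
BU^*(\zeta_1\otimes\kappa)=U^*(\rho(\omega)\otimes1)UX\kappa ,
\]
and similarly for $B'$. Thus \eqref{ZZ} becomes
\[
\langle UX\kappa,\rho(\omega)^*\eta_{\omega'}\otimes\kappa'\rangle
=\langle\rho(\omega')^*\eta_\omega\otimes\kappa,UY\kappa'\rangle .
\]
By Lemma \ref{basic} (3), this is the assertion for
$u=\hat\Lambda(a_\omega^*a_{\omega'})$. Both sides of the assertion are linear
in $u$ and continuous for the graph norm of $\hat T$, so Lemma \ref{basic} (4)
finishes the proof.
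\end{proof}

\subsection{The projection onto the graph}

Let $\xi\in\Pc$, and let $e\in N$ be the support of $\omega_\xi$. We introduce
the projections
\[
p_\xi=\alpha(e)(1\otimes JeJ),\qquad q_\xi=\alpha(1-e)(1\otimes JeJ)
\]
on $H\otimes K$. The range of $p_\xi+q_\xi$ is
$H\otimes\overline{N\xi}=\overline{\Col(N)\xi}$. If $\omega_\xi$ is faithful,
then $p_\xi=1$ and $q_\xi=0$. Regard $(H\otimes K)\oplus(H\otimes K)$ as a real
Hilbert space, and let $P_\xi$ be the orthogonal projection onto
\[
\G_\xi=\overline{\{(X\xi,Y\xi):(X,Y)\in\G(N)\}} .
\]
From now on, $h(t)=\sqrt{t(1-t)}$ for $t\in[0,1]$.

\begin{proposition}\label{proj}
There is a positive contraction $r_\xi$ on $H\otimes K$ such that
\[
P_\xi(s,0)=(r_\xi s,\ \tilde Jh(r_\xi)s),\qquad\forall s\in H\otimes K .
\]
The range of $r_\xi$ is contained in that of $p_\xi+q_\xi$, and the range of
$h(r_\xi)$ is a dense subspace of the range of $p_\xi$.
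\end{proposition}

\begin{proof}
Write $p=p_\xi$ and $q=q_\xi$. Choose an n.s.f.\ weight $\theta_1$ on
$(1-e)N(1-e)$, and put $\theta(x)=\omega_\xi(x)+\theta_1((1-e)x(1-e))$. Then
$\theta$ is an n.s.f.\ weight on $N$ with $e$ in its centralizer, and
\[
JeJ\Lambda_\theta(y)=\Lambda_\theta(ye)=y\xi,\qquad y\in\n_\theta .
\]
Let $T=\tilde T_\theta$, and let $c=\alpha(x^*)(u\otimes\Lambda_\theta(y))$ be
one of the vectors in Theorem \ref{vaes} (1). Applying $p$ to $c$ or to $Tc$
amounts to replacing $x,y$ by $xe,ye$. Hence $pT\subset Tp$, so $p$ reduces $T$
and $\tilde\nabla_\theta$, and the vectors $pc$ span a core for the restriction
$T_p$ of $T$ to the range of $p$. We claim that
\begin{equation}\label{graph}
\G_\xi=\operatorname{Graph}(T_p)\oplus
\bigl(q(H\otimes K)\times q(H\otimes K)\bigr).
\end{equation}

By Lemma \ref{gen}, applied to $xe$ and $ye$, we have $(pc,Tpc)\in\G_\xi$.
Taking $x=1-e$ in that lemma gives $(\alpha(1-e)(u\otimes y\xi),0)\in\G_\xi$
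for all $y\in N$ and $u\in D(\hat T)$. Hence $q(H\otimes K)\times\{0\}$ lies in
$\G_\xi$, and so does $\{0\}\times q(H\otimes K)$ by symmetry. This proves the
inclusion $\supset$.

Conversely, let $(X,Y)\in\G(N)$. Since $JeJ\xi=\xi$, the vectors $X\xi$ and
$Y\xi$ lie in the range of $p+q$, and $pX\xi=\alpha(e)X\xi$. Using
\eqref{Jalpha} and $\tilde J=U_\alpha^*(\hat J\otimes J)$, we find
\begin{align*}
\langle pX\xi,\tilde Jc\rangle
&=\langle\alpha(e)X\xi,
(1\otimes Jx^*J)\tilde J(u\otimes\Lambda_\theta(y))\rangle\\
&=\langle XJx\xi,\tilde J(u\otimes JeJ\Lambda_\theta(y))\rangle
=\langle U_\alpha XJx\xi,\hat Ju\otimes Jy\xi\rangle .
\end{align*}
The same computation gives
\[
\langle\tilde JTc,pY\xi\rangle
=\langle\hat J\hat Tu\otimes Jx\xi,U_\alpha YJy\xi\rangle .
\]
These two numbers are equal by Lemma \ref{weak}. The vectors $\tilde Jc$ span a
core for $T^*$, and $T^*\tilde Jc=\tilde JTc$. Hence $pY\xi\in D(T)$ and
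$TpY\xi=pX\xi$. As $T^{-1}=T$, this proves \eqref{graph}.

For $s$ in the range of $p$, the point of $\operatorname{Graph}(T_p)$ nearest
to $(s,0)$ is
\[
\bigl((1+\tilde\nabla_\theta)^{-1}s,\
\tilde J\tilde\nabla_\theta^{1/2}(1+\tilde\nabla_\theta)^{-1}s\bigr).
\]
Set $r_\xi=(1+\tilde\nabla_\theta)^{-1}p+q$. Then
$h(r_\xi)=\tilde\nabla_\theta^{1/2}(1+\tilde\nabla_\theta)^{-1}p$. All
assertions now follow from \eqref{graph} and the injectivity of
$\tilde\nabla_\theta$.
\end{proof}

\subsection{Approximation by normal functionals}

For $A\in\Col(N)$ and a positive functional $m$ on $N$, normal or not, define
\[
d_N(A,m)=\inf\bigl\{m\bigl((A-X)^*(A-X)+Y^*Y\bigr):(X,Y)\in\G(N)\bigr\}.
\]
This is a weak$^*$ upper semicontinuous function of $m$. For $\xi\in\Pc$ we
have
\begin{equation}\label{dist}
d_N(A,\omega_\xi)=\operatorname{dist}\bigl((A\xi,0),\G_\xi\bigr)^2 .
\end{equation}

\begin{proposition}\label{approx}
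Let $m$ be a positive functional on $N$. There is a net $(\psi_j)$ in $N_*^+$
which converges weak$^*$ to $m$ and satisfies
\[
\lim_jd_N(A,\psi_j)=d_N(A,m),\qquad\forall A\in\Col(N).
\]
\end{proposition}

\begin{proof}
The assertion says that a certain point lies in the closure of a certain subset
of the product space $N^*\times\mathbb{R}^{\Col(N)}$. It therefore suffices to
treat finitely many columns $A_1,\dots,A_n$. Let $D$ be the set of self-adjoint
$b\in N$ for which there are $(X_i,Y_i)\in\G(N)$, $1\le i\le n$, with
\begin{equation}\label{defD}
\sum_{i=1}^n\bigl((A_i-X_i)^*(A_i-X_i)+Y_i^*Y_i\bigr)\le b .
\end{equation}
The set $D$ is convex, because $X\mapsto X^*X$ is operator convex, and
$D+N^+\subset D$.

We check that $D$ is weak$^*$-closed. By the Krein--\v Smulian theorem, it is
enough to consider a bounded net in $D$ with weak$^*$ limit $b$. By
\eqref{defD}, the corresponding columns are bounded. Along a subnet they
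converge weak$^*$, and the limits are adjoint pairs. Since
$X\mapsto\|X\kappa\|^2$ is weak$^*$ lower semicontinuous for each $\kappa\in K$,
the limits satisfy \eqref{defD} for $b$. Thus $b\in D$.

For a positive functional $\psi$ put
$k(\psi)=\inf\psi(D)=\sum_id_N(A_i,\psi)$. A self-adjoint normal functional
which is bounded below on $D$ is positive. So the Hahn--Banach theorem shows
that, for self-adjoint $b\in N$,
\begin{equation}\label{bipolar}
k(\psi)\le\psi(b)\ \text{ for all }\psi\in N_*^+
\quad\Longrightarrow\quad b\in D .
\end{equation}

Consider the convex cone $Q=\{(\psi,t):\psi\in N_*^+,\ t\le k(\psi)\}$ in
$N^*_{sa}\times\mathbb{R}$. We claim that $(m,k(m))$ lies in its weak$^*$
closure. If not, there are a self-adjoint $b\in N$ and $\beta\in\mathbb{R}$
such that
\[
\psi(b)\ge\beta t\ \text{ for all }(\psi,t)\in Q,\qquad m(b)<\beta k(m).
\]
As $(0,-1)\in Q$, we have $\beta\ge0$. If $\beta=0$, then $b\ge0$, contradicting
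$m(b)<0$. So we may assume that $\beta=1$. Then $b\in D$ by \eqref{bipolar},
whence $k(m)\le m(b)$, again a contradiction.

The claim provides a net $(\psi_j)$ in $N_*^+$ converging weak$^*$ to $m$ with
$\liminf_jk(\psi_j)\ge k(m)$. Each summand $d_N(A_i,\cdot\,)$ of $k$ is upper
semicontinuous. Hence $d_N(A_i,\psi_j)\to d_N(A_i,m)$ for every $i$.
\end{proof}

\section{Invariant means and equivariant expectations}

Let $\alpha$ be an action on $N$, and let $N_0\subset N$ be a unital von
Neumann subalgebra with $\alpha(N_0)\subset M\vt N_0$. We write $K_0$, $J_0$,
$\Pc_0$, $\tilde J_0$ and $U_0$ for the objects associated with the restricted
action. Note that $\Col(N_0)\subset\Col(N)$ and $\G(N_0)\subset\G(N)$. A
conditional expectation $E:N\to N_0$ is \emph{equivariant} if
\[
E((\omega\otimes\iota)\alpha(x))=(\omega\otimes\iota)\alpha(E(x)),\qquad
\forall x\in N,\ \omega\in M_* .
\]
For $N_0=\C$, such a map is the same thing as an invariant mean.

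\begin{lemma}\label{expect}
Let $E:N\to N_0$ be an equivariant conditional expectation. Then
\[
d_N(A,\psi\circ E)=d_{N_0}(A,\psi)
\]
for all $A\in\Col(N_0)$ and all positive functionals $\psi$ on $N_0$.
\end{lemma}

\begin{proof}
The inequality $\le$ follows from $\G(N_0)\subset\G(N)$. For the converse, let
$X\in\Col(N)$. For every finite set $S$ of indices, the Schwarz inequality
gives
\[
\sum_{k\in S}E(X_k)^*E(X_k)\le E\Bigl(\sum_{k\in S}X_k^*X_k\Bigr)\le E(X^*X).
\]
So the entries $E(X_k)$ define a column $E(X)\in\Col(N_0)$, and
$E(X)^*E(X)\le E(X^*X)$. Since the series \eqref{series} converges in norm,
equivariance yields
\[
E(L_{\omega,\eta}(X))=L_{\omega,\eta}(E(X)).
\]
Hence $(E(X),E(Y))\in\G(N_0)$ whenever $(X,Y)\in\G(N)$. As $E(A)=A$, we also
have
\[
E\bigl((A-X)^*(A-X)+Y^*Y\bigr)\ge(A-E(X))^*(A-E(X))+E(Y)^*E(Y).
\]
Applying $\psi$ and taking the infimum gives the inequality $\ge$.
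\end{proof}

The next proposition is the key step of the paper.

\begin{proposition}\label{key}
Assume that there is an equivariant conditional expectation $E:N\to N_0$, and
let $\xi_0\in\Pc_0$. There are a bounded family $(\xi_j)$ in $\Pc$ and an
ultrafilter $\Uf$ on its index set such that
\[
v(A\xi_0)=(A\xi_j)_\Uf,\qquad A\in\Col(N_0),
\]
defines an isometry $v:H\otimes\overline{N_0\xi_0}\to(H\otimes K)^\Uf$
satisfying
\[
\tilde Jvs=v\tilde J_0s,\qquad\forall s\in p_{\xi_0}(H\otimes K_0).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{approx} to $m=\omega_{\xi_0}\circ E$, and write
$\psi_j=\omega_{\xi_j}$ with $\xi_j\in\Pc$. After passing to a tail, the net
$(\xi_j)$ is bounded. Let $\Uf$ be an ultrafilter containing all tails. For
$A\in\Col(N_0)$ we have
\[
\lim_j\|A\xi_j\|^2=m(A^*A)=\|A\xi_0\|^2,
\]
so $v$ is a well-defined isometry.

Let $P=(P_{\xi_j})_\Uf$ and $r=(r_{\xi_j})_\Uf$ be the operators induced on the
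ultrapowers, and put $P_0=P_{\xi_0}$, $r_0=r_{\xi_0}$. Since
$\G(N_0)\subset\G(N)$, the map $v\oplus v$ sends $\G_{\xi_0}$ into the range of
the projection $P$. Let $s=A\xi_0$ with $A\in\Col(N_0)$. By \eqref{dist},
Proposition \ref{approx} and Lemma \ref{expect},
\begin{align*}
\|(vs,0)-P(vs,0)\|^2&=\lim_jd_N(A,\psi_j)=d_N(A,m)
=d_{N_0}(A,\omega_{\xi_0})\\
&=\|(vs,0)-(v\oplus v)P_0(s,0)\|^2 .
\end{align*}
The range of $P$ has only one point nearest to $(vs,0)$. Therefore
\[
P(vs,0)=(v\oplus v)P_0(s,0).
\]
By continuity this holds for all $s$ in the domain of $v$. Polynomial
approximation shows that $(h(r_{\xi_j}))_\Uf=h(r)$. Thus Proposition
\ref{proj}, applied to $N$ and to $N_0$, gives
\[
rvs=vr_0s,\qquad \tilde Jh(r)vs=v\tilde J_0h(r_0)s .
\]
The first identity implies $h(r)vs=vh(r_0)s$. The second then reads
\[
\tilde Jv\,h(r_0)s=v\tilde J_0\,h(r_0)s .
\]
The vectors $h(r_0)s$ are dense in the range of $p_{\xi_0}$, and the proof is
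complete.
\end{proof}

\begin{theorem}\label{mean}
Let $\alpha$ be an action of a locally compact quantum group on a von Neumann
algebra $N$. The following conditions are equivalent:
\begin{itemize}
\item[(1)] $\alpha$ has an invariant mean;
\item[(2)] there is a net $(\xi_i)$ of unit vectors in $\Pc$ such that
\[
\lim_i\|U_\alpha(\eta\otimes\xi_i)-\eta\otimes\xi_i\|=0,
\qquad\forall\eta\in H;
\]
\item[(3)] $U_\alpha$ has the WCP.
\end{itemize}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): Apply Proposition \ref{key} with $N_0=\C$ and
$\xi_0=1$. Then $p_{\xi_0}=1$, $\tilde J_0=\hat J$ and
$v\eta=(\eta\otimes\xi_j)_\Uf$. Hence $\lim_\Uf\|\xi_j\|=1$ and
\[
\lim_\Uf\|\tilde J(\eta\otimes\xi_j)-\hat J\eta\otimes\xi_j\|=0,
\qquad\forall\eta\in H .
\]
Apply $\hat J\otimes J$ and use $J\xi_j=\xi_j$. After normalizing the vectors
and passing to a subnet, we obtain (2).

The implication (2) $\Rightarrow$ (3) is trivial.

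(3) $\Rightarrow$ (1): Let $(\xi_i)$ be a net as in the definition of the WCP.
We have
\[
\omega_{\xi_i}((\omega_\eta\otimes\iota)\alpha(x))
=\langle(1\otimes x)U_\alpha(\eta\otimes\xi_i),
U_\alpha(\eta\otimes\xi_i)\rangle ,
\]
so any weak$^*$ cluster point of $(\omega_{\xi_i})$ is an invariant mean.
\end{proof}

Theorem \ref{mean} is all that Sections 5 and 6 require. For a general
subalgebra $N_0$ we obtain the following. Write
$\pi(\omega)=(\omega\otimes\iota)U_\alpha$ and
$\pi_0(\omega)=(\omega\otimes\iota)U_0$. Let $\mathfrak B$ be the algebra of
operators on $K_0\oplus K$ generated by
\[
x\oplus x,\qquad J_0xJ_0\oplus JxJ,\qquad\pi_0(\omega)\oplus\pi(\omega)
\qquad(x\in N_0,\ \omega\in M_*).
\]
Its norm closure is a C$^*$-algebra.

\begin{theorem}\label{relative}
The following conditions are equivalent:
\begin{itemize}
\item[(1)] there is an equivariant conditional expectation of $N$ onto $N_0$;
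\item[(2)] $\|b_0\|\le\|b\|$ for all $b_0\oplus b\in\mathfrak B$.
\end{itemize}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): For each $\sigma$-finite projection $e\in N_0$, choose a
vector $\xi_e\in\Pc_0$ with support $e$. Let $v_e$ be the isometry given by
Proposition \ref{key}, with ultrafilter $\Uf_e$. Its definition shows that it
intertwines $1\otimes x$ and $\alpha(x)$ for $x\in N_0$. It also shows that
$v_e=1\otimes w_e$ for an isometry $w_e:J_0eJ_0K_0\to K^{\Uf_e}$, where we view
$H\otimes K^{\Uf_e}$ as a subspace of $(H\otimes K)^{\Uf_e}$.

The $\sigma$-finite projections are upward directed, and supports of normal
positive functionals are $\sigma$-finite. So each vector of $H\otimes K_0$ lies
in the range of $p_{\xi_e}=\alpha(e)(1\otimes J_0eJ_0)$ for all sufficiently
large $e$. Take the ultraproduct of the maps $w_e$ along an ultrafilter
containing all tails. We get an isometry $w$ from $K_0$ into an iterated
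ultrapower of $K$ such that, on all of $H\otimes K_0$,
\[
(1\otimes w)\alpha(x)=\alpha(x)(1\otimes w),\qquad
(1\otimes w)\tilde J_0=\tilde J(1\otimes w),
\]
and such that $wx=xw$, for $x\in N_0$. By \eqref{Jalpha} we also have
$wJ_0xJ_0=JxJw$. Hence the isometry $w'=JwJ_0$ intertwines both the left and
the right action of $N_0$.

Further, $U_\alpha(1\otimes w)=(1\otimes w')U_0$, so that
$\pi(\omega)w=w'\pi_0(\omega)$. Since $\pi$ and $\pi_0$ are multiplicative for
convolution, we obtain
\[
\pi(\omega_1)w'\pi_0(\omega_2)=\pi(\omega_1)\pi(\omega_2)w
=w'\pi_0(\omega_1)\pi_0(\omega_2).
\]
As $\pi_0$ is non-degenerate, $\pi(\omega_1)w'=w'\pi_0(\omega_1)$. Thus
$bw'=w'b_0$ for all $b_0\oplus b\in\mathfrak B$, and (2) follows.

(2) $\Rightarrow$ (1): This direction is known \cite{DD1}; we recall the
argument, which is as in \cite[Section 2]{NV}. By (2) and Arveson's theorem,
$b\mapsto b_0$ extends to a unital completely positive map
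$\Phi:B(K)\to B(K_0)$ which has all these $b$ in its multiplicative domain. So
$\Phi(N)$ commutes with $J_0N_0J_0$, and $\Phi$ restricts to a conditional
expectation $E$ of $N$ onto $N_0$. The unital completely positive map
$\iota\otimes\Phi$ on $M\vt B(K)$, defined by slicing with $M_*$, sends
$U_\alpha$ to the unitary $U_0$. Hence $U_\alpha$ lies in its multiplicative
domain, and
\[
(\iota\otimes\Phi)\alpha(x)=U_0^*(1\otimes E(x))U_0=\alpha(E(x)),
\qquad x\in N.\qedhere
\]
\end{proof}

\noindent\emph{Remark.} Condition (2) expresses that $L^2(N_0)$ is weakly
contained in $L^2(N)$ as an equivariant $N_0$-$N_0$-correspondence. In the
language of \cite{DD1,DD2}, every equivariantly amenable inclusion is therefore
strongly equivariantly amenable.

\section{Amenable unitary corepresentations}

\subsection{Bekka's theorem}

We first recall some notions from \cite{BCT,BT}. A unitary corepresentation $U$
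is \emph{left-amenable} if the action $x\mapsto U^*(1\otimes x)U$ on $B(H_U)$
has an invariant mean. It is \emph{right-amenable} if there is a state $m$ on
$B(H_U)$ with
\[
m\bigl((\omega\otimes\iota)(U(1\otimes x)U^*)\bigr)=\omega(1)m(x),\qquad
\forall x\in B(H_U),\ \omega\in M_* .
\]
Let $j:B(H_U)\to B(\overline{H_U})$ be the transpose map. The conjugate of $U$
is $\overline U=(R\otimes j)U$. Since $R\otimes j$ is an anti-isomorphism, $U$
is right-amenable exactly when $\overline U$ is left-amenable.

The tensor product of corepresentations is $U\times U'=U'_{13}U_{12}$. Let
$\ell(x)$ and $\wp(x)$ be left and right multiplication by $x\in B(H_U)$ on the
Hilbert--Schmidt operators $HS(H_U)$. The two Hilbert--Schmidt
corepresentations of $U$ are
\[
U_{HS}=(\iota\otimes\ell)(U)\,(R\otimes\wp)(U),\qquad
U_{HS'}=(R\otimes\wp)(U)\,(\iota\otimes\ell)(U).
\]
Identifying $HS(H_U)$ with a tensor product, we get unitary equivalences
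$U_{HS}\simeq\overline U\times U$ and $U_{HS'}\simeq U\times\overline U$. In
particular, $(\overline U)_{HS'}\simeq U_{HS}$.

\begin{theorem}\label{bekka}
Let $U$ be a unitary corepresentation of a locally compact quantum group.
\begin{itemize}
\item[(1)] $U$ is left-amenable if and only if $U_{HS'}$ has the WCP.
\item[(2)] $U$ is right-amenable if and only if $U_{HS}$ has the WCP.
\end{itemize}
\end{theorem}

\begin{proof}
Let $N=B(H_U)$ and $\alpha(x)=U^*(1\otimes x)U$. The standard form of $N$ is
given by $\ell$ on $K=HS(H_U)$, with $J\kappa=\kappa^*$, so that
$J\ell(x^*)J=\wp(x)$. Apply Theorem \ref{vaes} (4) to
$Z=(\iota\otimes\ell)(U)$. We get
\[
U_\alpha=(\hat J\otimes J)Z^*(\hat J\otimes J)Z
=(R\otimes\wp)(U)\,(\iota\otimes\ell)(U)=U_{HS'} .
\]
Hence (1) is a special case of Theorem \ref{mean}. Assertion (2) is (1) applied
to $\overline U$.
\end{proof}

\subsection{Left versus right}

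It is asked in \cite[Sections 4 and 6]{BCT} whether $U_{HS}$ and $U_{HS'}$ are
equivalent, and whether left- and right-amenability coincide. Both answers are
negative, so the two sides in Theorem \ref{bekka} cannot be interchanged.

\begin{proposition}\label{example}
There is a bicrossed product of two countable discrete groups with a unitary
corepresentation $U$ which is right-amenable but not left-amenable. In
particular, $U_{HS}$ has the WCP and $U_{HS'}$ does not.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the free group of rank two. Let $\Gamma_1$ and $\Gamma_2$ be
the kernels of surjections of $\Gamma$ onto $\mathbb Z$ and onto
$\mathbb Z_2*\mathbb Z_3$, respectively. Both are free of countably infinite
rank. So we may form an HNN extension $G=\langle\Gamma,t\rangle$ with
$\Gamma\cap t\Gamma t^{-1}=\Gamma_1$ and $\Gamma\cap t^{-1}\Gamma t=\Gamma_2$.

Let $(g_n)_{n\ge1}$ and $(h_n)_{n\ge1}$ be transversals for $\Gamma/\Gamma_1$
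and $\Gamma/\Gamma_2$, and put $s_n=g_nth_n^{-1}$. In the Bass--Serre tree
\cite{Se}, with vertex set $G/\Gamma$, the vertices $s_n\Gamma=g_nt\Gamma$ and
$s_n^{-1}\Gamma=h_nt^{-1}\Gamma$ list each neighbour of $\Gamma$ exactly once.
Reduced words in the $s_n^{\pm1}$ therefore correspond bijectively to paths
without backtracking which start at $\Gamma$. So the group $F$ generated by the
$s_n$ acts simply transitively on $G/\Gamma$. This means that $G=F\Gamma$ and
$F\cap\Gamma=\{1\}$.

For $\gamma\in\Gamma$ and $s\in F$, write $\gamma s=(\gamma\tr s)(\gamma\tl s)$
with $\gamma\tr s\in F$ and $\gamma\tl s\in\Gamma$. Then $\tr$ is the action of
$\Gamma$ on $F\cong G/\Gamma$, and $\tl$ is a right action of $F$ on the set
$\Gamma$. The set $O=\{s_n:n\ge1\}$ is a $\tr$-orbit isomorphic to
$\Gamma/\Gamma_1$, so it has a $\Gamma$-invariant mean. The set $O^{-1}$ is a
$\tr$-orbit isomorphic to $\Gamma/\Gamma_2$, so it has none.

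Let $(M,\Delta)$ be the bicrossed product of this matched pair \cite{BS,VV}.
Thus $M$ is the crossed product of $\ell^\infty(\Gamma)$ by $F$. It is
generated by the minimal projections $q_\gamma$ of $\ell^\infty(\Gamma)$ and a
unitary representation $(z_s)_{s\in F}$ with
$z_s^*q_\gamma z_s=q_{\gamma\tl s}$, and
\[
\Delta(q_\gamma z_s)=\sum_{\gamma_1\gamma_2=\gamma}
q_{\gamma_1}z_{\gamma_2\tr s}\otimes q_{\gamma_2}z_s .
\]
Let $(e_{s,s'})$ be the matrix units of $B(\ell^2(O))$, and set
\[
U=\sum_{\gamma\in\Gamma,\ s\in O}q_\gamma z_s\otimes e_{\gamma\tr s,\,s}.
\]
This is the product of the unitaries
$\sum_{\gamma,s}q_\gamma\otimes e_{\gamma\tr s,s}$ and
$\sum_sz_s\otimes e_{s,s}$. The formula for $\Delta$ shows that $U$ is a
corepresentation.

We have
\[
U(1\otimes e_{s,s'})U^*=\sum_{\gamma,\gamma'}
z_sq_{\gamma\tl s}\,q_{\gamma'\tl s'}z_{s'}^*\otimes
e_{\gamma\tr s,\,\gamma'\tr s'} .
\]
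A non-zero diagonal term requires $\gamma s=\gamma's'$, that is,
$\gamma=\gamma'$ and $s=s'$. Let $\mathbb E$ be the normal conditional
expectation of $B(\ell^2(O))$ onto $\ell^\infty(O)$. By normality we obtain
\[
(\iota\otimes\mathbb E)(U(1\otimes x)U^*)
=\sum_\gamma q_\gamma\otimes\gamma\cdot\mathbb E(x),\qquad x\in B(\ell^2(O)),
\]
where the dot denotes the action induced by $\tr$. Composing a
$\Gamma$-invariant mean on $O$ with $\mathbb E$ shows that $U$ is
right-amenable.

On the other hand,
\[
U^*(1\otimes e_{s,s})U=\sum_{\gamma\tr s'=s}q_{\gamma\tl s'}\otimes e_{s',s'} .
\]
For each $g\in\Gamma$ there is exactly one pair $(\gamma,s')$ with
$\gamma s'=sg$, and it satisfies $s'^{-1}=g^{-1}\tr s^{-1}$. Identify
$\ell^\infty(O)$ with $\ell^\infty(O^{-1})$ by inversion. Then
\[
U^*(1\otimes f)U=\sum_gq_g\otimes g^{-1}\cdot f,\qquad
f\in\ell^\infty(O^{-1}).
\]
If $U$ were left-amenable, restriction would give a $\Gamma$-invariant mean on
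$O^{-1}$, which is impossible. The last assertion follows from Theorem
\ref{bekka}.
\end{proof}

\section{Amenability versus co-amenability}

We can now settle the problem stated at the beginning. The passage from Theorem
\ref{bekka} to the next result follows the route taken in \cite[Section 9]{BCT}
for discrete Kac algebras.

\begin{theorem}\label{main}
A locally compact quantum group $(M,\Delta)$ is amenable if and only if
$(\hat M,\hat\Delta)$ is co-amenable.
\end{theorem}

\begin{proof}
Co-amenability of the dual implies amenability by \cite[Theorem 3.2]{BT}.
Conversely, let $m$ be an invariant mean for $\Delta$. If $\alpha$ is an action
on $N$ and $\psi$ a normal state on $N$, then
$x\mapsto m((\iota\otimes\psi)\alpha(x))$ is an invariant mean for $\alpha$,
because
\[
(\iota\otimes\psi)\alpha\bigl((\omega\otimes\iota)\alpha(x)\bigr)
=(\omega\otimes\iota)\Delta\bigl((\iota\otimes\psi)\alpha(x)\bigr).
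\]
In particular, $\overline W$ is left-amenable, so $W$ is right-amenable. By
Theorem \ref{bekka}, $W_{HS}\simeq\overline W\times W$ has the WCP. It follows
that
\[
|\omega(1)|\le\|(\omega\otimes\iota)(\overline W\times W)\|,
\qquad\forall\omega\in M_* .
\]

The corepresentation identity for $\overline W$ reads
$W_{12}^*\overline W_{23}W_{12}=\overline W_{13}\overline W_{23}$, that is,
\[
W_{12}\overline W_{13}=\overline W_{23}W_{12}\overline W_{23}^{\,*}.
\]
The left-hand side is $\overline W\times W$ with its last two legs flipped.
Thus $\overline W\times W$ is equivalent to a multiple of $W$, and
$|\omega(1)|\le\|\lambda(\omega)\|$ for all $\omega\in M_*$. Consequently,
$\lambda(\omega)\mapsto\omega(1)$ extends to a bounded functional $\epsilon$ on
$\hat A_r$. It is non-zero and multiplicative, hence a state, and
$(\iota\otimes\epsilon)W=1$.
\end{proof}

Each known characterization of co-amenability now becomes a characterization of
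amenability. In the next statement, (3) and (4) are the quantum versions of the
theorems of Hulanicki and Leptin. The equivalence with (5) confirms a
conjecture of C.-K.~Ng and A.~Viselter \cite{NV}.

\begin{corollary}
For a locally compact quantum group $(M,\Delta)$, the following conditions are
equivalent:
\begin{itemize}
\item[(1)] $(M,\Delta)$ is amenable;
\item[(2)] $W$ has the WCP;
\item[(3)] the canonical map from the universal C$^*$-algebra of the dual onto
$\hat A_r$ is injective;
\item[(4)] the Banach algebra $\hat M_*$ has a bounded approximate identity;
\item[(5)] $\hat A_r$ is nuclear and has a state $\phi$ with
$(\iota\otimes\phi)(W^*(1\otimes x)W)=\phi(x)1$ for all $x\in\hat A_r$.
\end{itemize}
If the scaling group is trivial, they are also equivalent to:
\begin{itemize}
\item[(6)] $\hat A_r$ is nuclear and has a tracial state.
\end{itemize}
\end{corollary}

\begin{proof}
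By \cite[Theorem 3.1]{BT}, each of (2), (3) and (4) is equivalent to
co-amenability of the dual. By \cite[Theorem 3.2]{NV}, co-amenability of the
dual implies (5), and (5) implies (1). The same theorem gives both implications
for (6) when the scaling group is trivial. Theorem \ref{main} closes the
circle.
\end{proof}

\noindent\emph{Remark.} M.~Daws and V.~Runde \cite{DR} showed that Reiter's
properties $(P_1)$ and $(P_2)$ are equivalent to amenability and to
co-amenability of the dual, respectively. By Theorem \ref{main}, the two
properties coincide for every locally compact quantum group.

\end{document}
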